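\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Homogeneous kernels bounded on Lipschitz graphs]
{The odd homogeneous kernels in the plane\\
that are $L^2$-bounded on all Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact smoothness that an odd kernel $\Omega(\arg z)/|z|$ needs in
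order to be $L^2$-bounded on every Lipschitz graph in the plane: $\Omega$ must
have one derivative in $L^2$. The same condition is necessary and sufficient for
the corresponding operator to be $L^2(\mu)$-bounded whenever $\mu$ has linear
growth and the Cauchy transform is $L^2(\mu)$-bounded. For homogeneous kernels
this gives the optimal form of theorems of Coifman, David and Meyer and of Tolsa.
The proof rests on pointwise comparisons between sign-changing Menger
curvature-like permutations.
\end{abstract}

\maketitle

\section{Introduction}

Let us first fix the setting, which is the complex plane everywhere except in
Theorem~\ref{thT1} and Section~\ref{sec5}.

The open disc with centre $z$ and radius $r$ is denoted by $B(z,r)$, and $\HH$ is
the length measure. A positive Radon measure $\mu$ has \textit{linear growth}
with constant $c_0$ if $\mu(B(z,r))\le c_0r$ for all $z\in\C$ and $r>0$. A
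\textit{Lipschitz graph of slope at most $L$} is a rotated copy of a set
$\{x+iA(x):x\in\R\}$, where $A$ is real and $L$-Lipschitz.

A function $\Omega$ on $\T=\R/2\pi\mathbb{Z}$ is called \textit{odd} if
$\Omega(\theta+\pi)=-\Omega(\theta)$. With a continuous odd $\Omega:\T\to\C$ we
associate the kernel and the truncated operators
$$
K_\Omega(z):=\frac{\Omega(\arg z)}{|z|},\qquad
T_{\Omega,\eps}\,g(z):=\int_{|z-\zeta|\ge\eps}K_\Omega(z-\zeta)g(\zeta)\,d\mu(\zeta),
\qquad \eps>0.
$$
Let $\|T_\Omega\|_\mu$ be the supremum over $\eps$ of their norms in $L^2(\mu)$.
When it is finite, $T_\Omega$ is called \textit{$L^2(\mu)$-bounded}. Boundedness
\textit{on a curve} $\Gamma$ refers to $\mu=\HH\lfloor\Gamma$. The choice
$\Omega(\theta)=e^{-i\theta}$ gives the Cauchy transform, for which we write
$\CC_\eps$ and $\CC$.

Calder\'on \cite{Cal} proved that $\CC$ is bounded on Lipschitz graphs of small
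slope, and Coifman, McIntosh and Meyer \cite{CMM} proved it for all Lipschitz
graphs. Other kernels were treated soon afterwards.

\begin{theoremA}[\cite{CDM}]\label{thCDM}
If $\Omega\in C^\infty(\T)$ is odd, then $T_\Omega$ is bounded on every Lipschitz
graph.
\end{theoremA}

This was extended to Ahlfors-David regular curves by David \cite{Dav}, and it is
a cornerstone of the theory of uniform rectifiability \cite{DS}. Tolsa later
showed that the Cauchy transform controls the other operators for arbitrary
measures. For homogeneous kernels his result reads as follows.

\begin{theoremA}[\cite{T04}]\label{thTolsa}
Let $\Omega\in C^\infty(\T)$ be odd and let $\mu$ have linear growth. If $\CC$ is
$L^2(\mu)$-bounded, then so is $T_\Omega$.
\end{theoremA}

\textit{How much smoothness do Theorems~\ref{thCDM} and~\ref{thTolsa} really
need?} Calder\'on-Zygmund theory asks only for H\"older continuity of the kernel,
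but the known proofs use much more. On Lipschitz graphs one can expand the kernel
into exponentials and apply Murai's sharp estimate \cite{Mur} to each of them.
This covers those $\Omega$ whose derivative has an absolutely convergent Fourier
series. Tolsa \cite{T09} proved that odd kernels of class $C^2$, homogeneous or
not, are bounded on uniformly rectifiable sets of any dimension, and
Girela-Sarri\'on \cite{GS} obtained Theorem~\ref{thTolsa} for this class. As far
as we know, no condition that is both necessary and sufficient has been found for
either theorem.

Our approach is through the \textit{curvature method} of Melnikov and Verdera
\cite{Mel,MV}. The \textit{Menger curvature} $c(z_1,z_2,z_3)$ is the reciprocal
of the radius of the circle through three points, and
$$
c^2(\mu):=\iiint c(z_1,z_2,z_3)^2\,d\mu(z_1)\,d\mu(z_2)\,d\mu(z_3).
$$
If one expands the squared $L^2(\mu)$-norm of $T_\Omega1$ into a triple integral
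and symmetrizes, one is led to the \textit{permutations}
\begin{equation}\label{perm}
\sum_{s\in\mathfrak{S}_3}K_\Omega(z_{s_1}-z_{s_2})
\overline{K_\Omega(z_{s_1}-z_{s_3})}.
\end{equation}
For the Cauchy kernel they equal $c(z_1,z_2,z_3)^2$. Chousionis, Mateu, Prat and
Tolsa \cite{CMPT,CMPTcap} showed that they are non-negative and at most a
multiple of $c^2$ for the kernels $\kappa_n(z)=(\Re z)^{2n-1}/|z|^{2n}$. In
general they change sign.

Chunaev, Mateu and Tolsa \cite{CMT} found a way to work with such kernels. They
compared the permutations of $\kappa_2$ and $\kappa_1$ pointwise, integrated the
comparison into an inequality between $L^2$-norms, and absorbed one norm into the
other. In this way they proved that the $L^2$-boundedness of $\kappa_2+t\kappa_1$
implies rectifiability for $t\in(-2,-\sqrt2)$.

In this paper their scheme is applied to the question of smoothness. A direct
comparison of (\ref{perm}) with $c^2$ costs two derivatives of $\Omega$, so we
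compare different objects. We write the kernel as $f(\arg z)/z$ and compare its
permutations with the mixed permutations of $f(\arg z)^2/z$ and $1/z$. The second
derivatives cancel in the difference, and the resulting norm inequality can be
closed by absorption. This gives the complete answer, stated in the next section.

\section{Main results}

Let $W^{1,2}$ be the space of absolutely continuous periodic functions with
square integrable derivative, normed by
$\|\Omega\|_{W^{1,2}}=\|\Omega\|_\infty+\|\Omega'\|_2$.

\begin{theorem}\label{th1}
For a continuous odd function $\Omega:\T\to\C$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\Omega\in W^{1,2}$;
\item[(b)] $T_\Omega$ is $L^2(\mu)$-bounded for every measure $\mu$ with linear
growth for which $\CC$ is $L^2(\mu)$-bounded;
\item[(c)] $T_\Omega$ is bounded on every Lipschitz graph;
\item[(d)] for some $\delta_0>0$, $T_\Omega$ is bounded on every Lipschitz graph
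of slope at most~$\delta_0$.
\end{enumerate}
In this case $\|T_\Omega\|_\mu\le C\|\Omega\|_{W^{1,2}}(\|\CC\|_\mu+c_0)$, where
$c_0$ is the growth constant of $\mu$ and $C$ is absolute.
\end{theorem}

The sufficiency of (a) comes from the next inequality, which does not assume that
any operator is bounded.

\begin{theorem}\label{th2}
Let $\Omega\in W^{1,2}$ be odd and let $\mu$ be a compactly supported measure with
linear growth constant $c_0$. Then, with an absolute constant $C$,
$$
\|T_{\Omega,\eps}1\|_{L^2(\mu)}\le C\|\Omega\|_{W^{1,2}}
\Big(\|\CC_\eps1\|_{L^2(\mu)}+c_0\sqrt{\mu(\C)}\Big),\qquad \eps>0.
$$
\end{theorem}

\begin{remark}
The condition (a) allows unbounded derivatives. For example, the kernel
$\operatorname{sgn}(\Re z)\,|\Re z|^{a}/|z|^{a+1}$ with $a>0$, which is $\kappa_n$
for $a=2n-1$, is bounded on all Lipschitz graphs if and only if $a>1/2$.

On the other hand, $\Omega(\theta)=\sum_{j\ge1}2^{-j}\cos((2^j+1)\theta)$ is
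H\"older continuous of every order less than $1$ and is not in $W^{1,2}$. Hence
there is an odd homogeneous Calder\'on-Zygmund kernel that is unbounded on some
Lipschitz graphs of arbitrarily small slope.
\end{remark}

For the operators of Calder\'on type studied in \cite{CDM} we obtain the
following. The case $F(s)=e^{its}$ recovers Murai's linear growth in $t$.

\begin{corollary}\label{cor}
Let $A:\R\to\R$ be $L$-Lipschitz and $F\in W^{1,2}([-L,L])$. Then the truncated
operators with kernel
$$
\frac{1}{x-y}\,F\Big(\frac{A(x)-A(y)}{x-y}\Big)
$$
are bounded in $L^2(\R)$, with norms at most $C(L)(\|F\|_\infty+\|F'\|_2)$.
\end{corollary}

Theorem~\ref{th2}, the implication (a)$\Rightarrow$(b) and Corollary~\ref{cor} are
proved in Section~\ref{sec3}. The implication (b)$\Rightarrow$(c) follows from
\cite{CMM}, (c)$\Rightarrow$(d) is trivial, and (d)$\Rightarrow$(a) is proved in
Section~\ref{sec4}. Section~\ref{sec5} concerns non-homogeneous kernels.

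\bigskip

Below, $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\le CY$ with an absolute constant
$C$, unless a dependence is indicated. We write $X\approx Y$ if
$X\lesssim Y\lesssim X$.

\section{The proof of Theorem~\ref{th2} and of the sufficiency in
Theorem~\ref{th1}}\label{sec3}

Let $\PP=\R/\pi\mathbb{Z}$ be the circle of directions, and let
$\theta_{xy}\in\PP$ be the direction of the line through $x$ and $y$. We have
$K_\Omega(z)=f(\arg z)/z$, where $f(\theta)=e^{i\theta}\Omega(\theta)$ is a
function on $\PP$ and $\|f\|_{W^{1,2}}\approx\|\Omega\|_{W^{1,2}}$.

Up to and including Lemma~\ref{lemmain}, all functions on $\PP$ are real and
continuous, and $\mu$ is a compactly supported measure with a \textit{bounded
density} with respect to area. No constant will depend on $\mu$. For such measures
no truncation is needed, and almost every triple of points is non-collinear. Put
$$
U_f(x):=\int\frac{f(\theta_{xy})}{x-y}\,d\mu(y),\qquad S:=\|U_1\|_{L^2(\mu)},
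\qquad d\sigma:=\tfrac16\,c^2\,d\mu\,d\mu\,d\mu .
$$

Consider a non-degenerate triangle with angles $\alpha_1\le\alpha_2\le\alpha_3$.
Let $a_i$ be the length and $\theta_i$ the direction of the side opposite to
$\alpha_i$, and let $f_i:=f(\theta_i)$. Write $\alpha=\alpha_1$ and
$\beta=\alpha_2$, so that $\beta<\pi/2$ and $\alpha+\beta\le2\pi/3$. Since
$ca_i=2\sin\alpha_i$,
\begin{equation}\label{sines}
\sin\alpha\approx\alpha,\quad \sin\beta\approx\sin(\alpha+\beta)\approx\beta,\quad
a_2\approx a_3,\quad c\approx\frac{\beta}{a_3},\quad
\frac{a_1}{a_3}\approx\frac{\alpha}{\beta}.
\end{equation}

The directions $\theta_1$ and $\theta_2$ are the endpoints of an arc $I\subset\PP$
of length $\alpha+\beta$. The point $\theta_3$ cuts $I$ into an arc $I_\beta$ of
length $\beta$ ending at $\theta_1$ and an arc $I_\alpha$ of length $\alpha$ ending
at $\theta_2$. Let $h$ be the continuous function on $\PP$ that vanishes outside
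$I$, is affine on $I_\alpha$ and on $I_\beta$, and equals $1/|I|$ at $\theta_3$.
Thus $\int h=1/2$.

With $\{i,j,k\}=\{1,2,3\}$, set
$$
\lambda_i:=\frac{2\cos\alpha_i}{c^2a_ja_k}
=\frac{\cos\alpha_i}{2\sin\alpha_j\sin\alpha_k}
=\frac{1-\cot\alpha_j\cot\alpha_k}{2},\qquad
p(f,g):=\frac12\sum_{i=1}^3\lambda_i(f_jg_k+f_kg_j).
$$
We have $\lambda_1+\lambda_2+\lambda_3=1$, which is Melnikov's identity. Expanding
the product below and averaging over the six permutations of the variables gives
\begin{equation}\label{MV}
\Re\int U_f\,\overline{U_g}\,d\mu=\int p(f,g)\,d\sigma,
\qquad\text{in particular}\qquad \sigma(\C^3)=S^2.
\end{equation}
The integrals converge absolutely because $\int|x-y|^{-1}d\mu(y)$ is bounded. The
comparison announced in the Introduction concerns the difference
\begin{equation}\label{Lambda}
\Lambda(f):=p(f^2,1)-p(f,f)=\frac12\sum_{i=1}^3\lambda_i(f_j-f_k)^2 .
\end{equation}

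We begin with the pointwise estimates.

\begin{lemma}\label{lempoint}
For every non-degenerate triangle the following holds.

$($i$)$ If $u=(f_2-f_3)/\alpha$ and $v=(f_3-f_1)/\beta$, then
$$
|\Lambda(f)|\lesssim\frac{\alpha}{\beta}\,u^2+v^2+|uv|.
$$

$($ii$)$ If $s\in\PP$ and $g_s(\theta)=|\sin(\theta-s)|$, then
$p(g_s,1)=-\tfrac12h(s)+O(1)$.
\end{lemma}

\begin{proof}
Since $f_2-f_1=\alpha u+\beta v$ and $\sum\lambda_i=1$,
$$
2\Lambda(f)=(1-\lambda_2)\alpha^2u^2+(1-\lambda_1)\beta^2v^2
+2\lambda_3\alpha\beta uv.
$$
By (\ref{sines}), $1+|\lambda_1|\lesssim\beta^{-2}$ and
$1+|\lambda_2|+|\lambda_3|\lesssim(\alpha\beta)^{-1}$. This proves (i).

Now let $u$ and $v$ be the same quotients for $g=g_s$, so that $|u|,|v|\le1$. We
have $p(g,1)=\frac12\sum(1-\lambda_i)g(\theta_i)$, and the coefficients here add up
to $1$. Using $\cot\alpha_3=-\cot|I|$, we get
$$
p(g,1)=g(\theta_3)+\tfrac14\big(1-\cot\alpha\cot|I|\big)\alpha u
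-\tfrac14\big(1-\cot\beta\cot|I|\big)\beta v .
$$
As $t\cot t=1+O(t^2)$ on $(0,2\pi/3]$, both $\alpha\cot\alpha\cot|I|$ and
$\beta\cot\beta\cot|I|$ equal $1/|I|+O(1)$. Hence
$$
p(g,1)=-\frac{u-v}{4|I|}+O(1).
$$
Finally, $(u-v)/|I|=-\int g'h'=\int g''h$, and $g''=2\delta_s-g$ in the sense of
distributions on $\PP$. So $(u-v)/|I|=2h(s)+O(1)$, and (ii) follows.
\end{proof}

The next lemma is the absorption step. It is modelled on the way Cotlar's identity
is used for the Hilbert transform \cite{Cot}.

\begin{lemma}\label{lemabs}
Let $\|f\|:=\|f\|_\infty+\|f'\|_q$, where $q=2$ or $q=\infty$. Suppose that
$\int|\Lambda(f)|\,d\sigma\lesssim\|f\|^2S^2$ for all $f$ with $\|f\|<\infty$. Then
$\|U_f\|_{L^2(\mu)}\lesssim\|f\|\,S$.
\end{lemma}

\begin{proof}
The number $N:=\sup\{\|U_f\|_{L^2(\mu)}:\|f\|\le1\}$ is finite, because $\mu$ has
bounded density and compact support. If $\|f\|\le1$, then $\|f^2\|\le2$, and
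(\ref{MV}) and (\ref{Lambda}) give
$$
\|U_f\|_{L^2(\mu)}^2=\Re\int U_{f^2}\overline{U_1}\,d\mu-\int\Lambda(f)\,d\sigma
\le2NS+CS^2 .
$$
Thus $N^2\le2NS+CS^2$, and so $N\lesssim S$.
\end{proof}

By Lemma~\ref{lempoint}(i), $|\Lambda(f)|\lesssim\|f'\|_\infty^2$. Hence
Lemma~\ref{lemabs} already settles the Lipschitz case:
\begin{equation}\label{lip}
\|U_f\|_{L^2(\mu)}\lesssim(\|f\|_\infty+\|f'\|_\infty)\,S.
\end{equation}

To go further, we feed (\ref{lip}) back into the permutations. It shows that
curvature cannot concentrate near one direction, much as Tanaka's formula bounds
the expected local time of a martingale. For $f\in W^{1,2}$ and a triangle, put
$$
m_f:=\Big(\frac1{|I|}\int_I|f'|^{3/2}\Big)^{2/3},\qquad
w_f:=\big(M(|f'|^{3/2})\big)^{2/3},
$$
where $M$ is the uncentred Hardy-Littlewood maximal operator on $\PP$. Then
\begin{equation}\label{max}
m_f\le w_f\ \text{ on }I,\qquad \|w_f\|_2\lesssim\|f'\|_2 .
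\end{equation}

\begin{lemma}\label{lemtime}
For every $f\in W^{1,2}$ we have $\int m_f^2\,d\sigma\lesssim\|f'\|_2^2\,S^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lempoint}(ii), (\ref{MV}) and (\ref{lip}), for every $s\in\PP$,
$$
\int h(s)\,d\sigma\le CS^2+2\|U_{g_s}\|_{L^2(\mu)}\,S\lesssim S^2 .
$$
By (\ref{max}), $m_f^2\le2\int_\PP w_f(s)^2h(s)\,ds$. It remains to integrate with
respect to $\sigma$ and use Fubini's theorem.
\end{proof}

\begin{remark}
Lemma~\ref{lemtime} does not yet control the term $uv$ in
Lemma~\ref{lempoint}(i). Indeed, $u$ is an average of $f'$ over $I_\alpha$, which
is much shorter than $I$ when the triangle has one very short side. The next two
lemmas show that such triangles carry little weight.
\end{remark}

For a function of $x\in\C$ and $r>0$, let $\|\cdot\|_*$ denote the norm in
$L^2(d\mu(x)\,dr/r)$. It is invariant under $r\mapsto tr$. Put
$\Theta_r(x):=\mu(B(x,r))/r$. The following estimate is a version of one half of
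Tolsa's theorem on square functions of densities \cite{T17}. We give a short proof
by another pointwise comparison of permutations.

\begin{lemma}\label{lemdens}
It holds that $\|\Theta_r-\Theta_{2r}\|_*\lesssim S$.
\end{lemma}

\begin{proof}
Let $\psi_r(a):=r^{-2}(2a-r)$ for $0\le a<r$ and $\psi_r(a):=0$ for $a\ge r$. Then
$$
\int_0^\infty\psi_r(a)\psi_r(b)\,\frac{dr}r=\frac{2a-b}{6b^3},\qquad 0<a\le b.
$$
Define
$$
\Psi_r(x):=\int\psi_r(|x-y|)\,d\mu(y),\qquad
\Phi_r(x):=\int\psi_r(|x-y|)\frac{x-y}{|x-y|}\,d\mu(y).
$$
Expanding the squares and symmetrizing, we get
$\|\Psi_r\|_*^2+\|\Phi_r\|_*^2=\frac1{18}\iiint J\,d\mu\,d\mu\,d\mu$, where
$$
J=(1+\cos\alpha_3)\frac{2a_1-a_2}{a_2^3}+(1+\cos\beta)\frac{2a_1-a_3}{a_3^3}
+(1+\cos\alpha)\frac{2a_2-a_3}{a_3^3}.
$$
Fubini's theorem applies because
$\int_0^\infty|\psi_r(a)\psi_r(b)|\,dr/r\le b^{-2}$ for $a\le b$.

Now $1+\cos\alpha_3=O(\beta^2)$, and the other two brackets equal $2+O(\beta^2)$.
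Moreover,
$$
a_1+a_2-a_3=a_1(1-\cos\beta)+a_2(1-\cos\alpha)=O(\beta^2a_3).
$$
Therefore $J=4(a_1+a_2-a_3)/a_3^3+O(\beta^2/a_3^2)=O(c^2)$ by (\ref{sines}), and so
$\|\Psi_r\|_*\lesssim S$.

Finally, $\Psi_r=\Theta_r-\widetilde\Theta_r$, where
$\widetilde\Theta_r(x):=2r^{-2}\int_0^r\mu(B(x,\rho))\,d\rho$, and
$r\,\partial_r\widetilde\Theta_r=2\Psi_r$. Consequently,
$$
\Theta_{2r}-\Theta_r=\Psi_{2r}-\Psi_r+2\int_1^2\Psi_{tr}\,\frac{dt}t,
$$
and Minkowski's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lemdir}
For every $F\in W^{1,2}$,
$$
\mathcal{D}(F):=\iiint_{|x-y|\le|x-z|}
\frac{(F(\theta_{xy})-F(\theta_{xz}))^2}{|x-y|^{2/3}|x-z|^{4/3}}
\,d\mu(x)\,d\mu(y)\,d\mu(z)\lesssim\|F\|_{W^{1,2}}^2\,S^2 .
$$
\end{lemma}

\begin{proof}
Assume that $\|F\|_{W^{1,2}}\le1$. For fixed $x$, let $\nu_r$ be the image of
$r^{-1}\mu\lfloor B(x,r)$ under $y\mapsto\theta_{xy}$. This is a measure on $\PP$
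of mass $\Theta_r$. Put
$$
\Theta^G_r:=\int G\,d\nu_r,\qquad
d(r,R):=\iint(F(\theta)-F(\theta'))^2\,d\nu_r(\theta)\,d\nu_R(\theta').
$$
For $j\ge0$, Fubini's theorem gives
\begin{align*}
E_j&:=\iint d(r,2^jr)\,\frac{dr}r\,d\mu(x)\\
&=\iiint\frac{(F(\theta_{xy})-F(\theta_{xz}))^2}
{2^{j+1}\max(|x-y|,2^{-j}|x-z|)^2}\,d\mu(x)\,d\mu(y)\,d\mu(z).
\end{align*}
Splitting the domain of $\mathcal{D}(F)$ into the sets where
$2^{j-1}\le|x-z|/|x-y|<2^j$, we obtain
\begin{equation}\label{split}
\mathcal{D}(F)\lesssim\sum_{j\ge1}2^{-j/3}E_j .
\end{equation}

We first estimate $E_0$. The directions of the three sides lie in $I$, and the
longer of any two sides has length at least $a_2$. So by (\ref{sines}) the
integrand of $E_0$ is at most $(|I|\,m_F/a_2)^2\lesssim c^2m_F^2$. By
Lemma~\ref{lemtime}, $E_0\lesssim S^2$.

Next let $G=F$ or $G=F^2$. In both cases $|G|\le1$ and
$|G(\theta)-G(\theta')|\le2|F(\theta)-F(\theta')|$. If $\Theta_{2r}>0$, let
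$G_0:=\Theta^G_{2r}/\Theta_{2r}$. Then
$$
\Theta^G_r-\Theta^G_{2r}=G_0(\Theta_r-\Theta_{2r})+\int(G-G_0)\,d\nu_r .
$$
Since $\nu_r\le2\nu_{2r}$, the square of the last integral is at most
$$
4\,\Theta_{2r}\int(G-G_0)^2d\nu_{2r}
=2\iint(G(\theta)-G(\theta'))^2\,d\nu_{2r}\,d\nu_{2r}\le8\,d(2r,2r).
$$
If $\Theta_{2r}=0$, then $\Theta^G_r=\Theta^G_{2r}=0$. Hence, by
Lemma~\ref{lemdens},
$$
\|\Theta^G_r-\Theta^G_{2r}\|_*\lesssim S+E_0^{1/2}\lesssim S .
$$
Telescoping, we get $\|\Theta^G_r-\Theta^G_{2^jr}\|_*\lesssim jS$ for $G=1$, $F$
and $F^2$.

From $d(r,R)=\Theta^{F^2}_r\Theta_R+\Theta^{F^2}_R\Theta_r-2\Theta^F_r\Theta^F_R$
it follows that
$$
d(r,R)=\tfrac12d(r,r)+\tfrac12d(R,R)+(\Theta^F_r-\Theta^F_R)^2
-(\Theta^{F^2}_r-\Theta^{F^2}_R)(\Theta_r-\Theta_R).
$$
Taking $R=2^jr$ and integrating, we find that $E_j\lesssim j^2S^2$ for $j\ge1$.
Together with (\ref{split}) this proves the lemma.
\end{proof}

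We can now compare the $L^2$-norms.

\begin{lemma}\label{lemmain}
For every $f\in W^{1,2}$ we have $\|U_f\|_{L^2(\mu)}\lesssim\|f\|_{W^{1,2}}\,S$.
\end{lemma}

\begin{proof}
In the notation of Lemma~\ref{lempoint}(i), H\"older's inequality gives
$|v|\lesssim m_f$ and $|u|\lesssim(\beta/\alpha)^{2/3}m_f$. Thus
$|\Lambda(f)|\lesssim(\beta/\alpha)^{2/3}m_f^2$, and by (\ref{sines}),
\begin{equation}\label{cL}
c^2|\Lambda(f)|\lesssim\frac{(\beta m_f)^2}{a_1^{2/3}a_3^{4/3}} .
\end{equation}
Let $\bar w$ be the mean of $w_f$ over $\PP$, and put
$$
F_1(\theta):=\int_0^\theta(w_f-\bar w),\qquad F_2(\theta):=\bar w\cos2\theta,
\qquad F_3(\theta):=\bar w\sin2\theta .
$$
These are functions on $\PP$, and $\|F_l\|_{W^{1,2}}\lesssim\|f'\|_2$ by
(\ref{max}). Since $|e^{2i\theta_1}-e^{2i\theta_3}|=2\sin\beta\approx\beta$,
$$
\beta m_f\le\int_{I_\beta}w_f\le|F_1(\theta_1)-F_1(\theta_3)|+\beta\bar w
\lesssim\sum_{l=1}^3|F_l(\theta_1)-F_l(\theta_3)| .
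$$
Insert this into (\ref{cL}), and take for $x$ the common vertex of the sides $a_1$
and $a_3$. By Lemma~\ref{lemdir},
$$
\int|\Lambda(f)|\,d\sigma\lesssim\sum_{l=1}^3\mathcal{D}(F_l)
\lesssim\|f'\|_2^2\,S^2 .
$$
Now apply Lemma~\ref{lemabs} with $q=2$.
\end{proof}

By taking real and imaginary parts, Lemma~\ref{lemmain} extends to complex $f$. It
remains to pass to general measures.

\begin{proof}[Proof of Theorem~\ref{th2}]
Assume that $\|\Omega\|_{W^{1,2}}\le1$. Then $\Omega$ is H\"older continuous of
order $1/2$, and $K=K_\Omega$ satisfies
\begin{equation}\label{CZ}
|K(z)|\le\frac1{|z|},\qquad
|K(z+w)-K(z)|\lesssim\frac{|w|^{1/2}}{|z|^{3/2}}\quad\text{if }|w|\le|z|/2 .
\end{equation}
Let $\phi:=(\pi\eps^2)^{-1}\chi_{B(0,\eps)}$ and $\mu_\eps:=\mu*\phi$. This measure
has bounded density and compact support.

Let $|w|<\eps$. By (\ref{CZ}), $K*\phi(z+w)=O(1/\eps)$ for all $z$, and
$K*\phi(z+w)=K(z)+O(\eps^{1/2}|z|^{-3/2})$ for $|z|\ge4\eps$. Integrating against
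$\mu$ and using the linear growth, we obtain
$$
K*\mu_\eps(x+w)=T_{\Omega,\eps}1(x)+O(c_0),\qquad x\in\C .
$$
Taking the norm in $L^2(\phi(w)\,dw\,d\mu(x))$ gives
$$
\|K*\mu_\eps\|_{L^2(\mu_\eps)}
=\|T_{\Omega,\eps}1\|_{L^2(\mu)}+O\big(c_0\sqrt{\mu(\C)}\big).
$$
The same holds for the Cauchy kernel. Lemma~\ref{lemmain}, applied to $\mu_\eps$,
finishes the proof.
\end{proof}

We will use the $T1$ theorem of Nazarov, Treil and Volberg \cite{NTV} in the
following form.

\begin{theoremA}[{\cite[Theorem 9.42]{Tbook}}]\label{thT1}
Let $\mu$ be a Radon measure on $\R^d$ with $\mu(B(x,r))\le c_0r^n$ for all $x$ and
$r$. Let $T_\eps$ be the truncated operators of an antisymmetric $n$-dimensional
Calder\'on-Zygmund kernel. If
$\|T_\eps\chi_Q\|_{L^2(\mu\lfloor Q)}\le c_1\sqrt{\mu(Q)}$ for all cubes $Q$ and all
$\eps>0$, then the $T_\eps$ are uniformly bounded in $L^2(\mu)$. The bound depends
only on $c_0$, $c_1$, the dimensions and the constants of the kernel.
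\end{theoremA}

\begin{proof}[Proof of {\rm(a)$\Rightarrow$(b)} and of the norm bound in
Theorem~\ref{th1}]
Multiplying $\Omega$ and $\mu$ by constants, we may assume that
$\|\Omega\|_{W^{1,2}}=1$ and $\|\CC\|_\mu+c_0=1$. For a square $Q$,
Theorem~\ref{th2} applied to $\mu\lfloor Q$ gives
$$
\|T_{\Omega,\eps}\chi_Q\|_{L^2(\mu\lfloor Q)}\lesssim
\|\CC_\eps\chi_Q\|_{L^2(\mu\lfloor Q)}+\sqrt{\mu(Q)}\lesssim\sqrt{\mu(Q)} .
$$
By (\ref{CZ}) and Theorem~\ref{thT1}, $\|T_\Omega\|_\mu\lesssim1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Put $\Omega(\theta):=F(\tan\theta)/\cos\theta$ for $|\theta|\le\arctan L$. Extend
it to an odd function with
$\|\Omega\|_{W^{1,2}}\le C(L)(\|F\|_\infty+\|F'\|_2)$. Then
$K_\Omega(x+iy)=F(y/x)/x$ for $|y|\le L|x|$.

Let $\mu$ be the image of Lebesgue measure under $x\mapsto x+iA(x)$. By \cite{CMM},
$\|\CC\|_\mu\le C(L)$, so the norm bound of Theorem~\ref{th1} applies. The
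truncations on the graph and on $\R$ differ by at most $C(L)\|F\|_\infty$ times the
Hardy-Littlewood maximal operator.
\end{proof}

\section{The proof of the necessity in Theorem~\ref{th1}}\label{sec4}

Assume (d) and fix $\delta:=\min(\delta_0/5,1/100)$. In this section constants may
depend on $\delta$.

The plan is to average over rotations. This separates the Fourier modes of $\Omega$
and reduces the problem to a lower bound for the operators $T_{m,\eps}$ associated
with $\Omega(\theta)=e^{im\theta}$, $m$ odd. Their permutations can be computed
exactly. We keep the notation for triangles from Section~\ref{sec3}.

\begin{lemma}\label{lemmode}
Let $p_m$ be the permutations $(\ref{perm})$ for $\Omega(\theta)=e^{im\theta}$,
where $m$ is odd. Then
$$
\Big|p_m-\frac{3m^2+1}{4}\,c^2\Big|\le C(m)\,(\alpha+\beta)\,c^2 .
$$
\end{lemma}

\begin{proof}
Since $p_{-m}=p_m$, we may assume that $m=2n+1$ with $n\ge0$. We have
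$$
p_m=2\sum_{i=1}^3\frac{\cos m\alpha_i}{a_ja_k}
=c^2\,\frac{\tau(\alpha)+\tau(\beta)-\tau(\alpha+\beta)}
{2\sin\alpha\sin\beta\sin(\alpha+\beta)},
$$
where $\tau(t):=\sin t\cos mt=\frac12\big(\sin(2n+2)t-\sin2nt\big)$. The identity
$$
\sin2l\alpha+\sin2l\beta-\sin2l(\alpha+\beta)
=4\sin l\alpha\,\sin l\beta\,\sin l(\alpha+\beta)
$$
shows that
$$
p_m=c^2(D_{n+1}-D_n),\qquad
D_l:=\frac{\sin l\alpha}{\sin\alpha}\cdot\frac{\sin l\beta}{\sin\beta}\cdot
\frac{\sin l(\alpha+\beta)}{\sin(\alpha+\beta)} .
$$
Here $D_l$ is a trigonometric polynomial in $(\alpha,\beta)$ that equals $l^3$ at
the origin, and $(n+1)^3-n^3=(3m^2+1)/4$. For collinear points $p_m=c=0$.
\end{proof}

Thus we need curves whose curvature is bounded below and is carried by very thin
triangles. We build them from complex Riesz products.

\begin{lemma}\label{lemcurve}
For every $N\ge1$ there is a smooth $3\delta$-Lipschitz function $A$ with the
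following property. The length measure $\mu_N$ on
$\Gamma_N:=\{x+iA(x):-1\le x\le8\}$ satisfies
$$
1\lesssim c^2(\mu_N)<\infty,\qquad
\iiint(\alpha+\beta)\,c^2\,d\mu_N\,d\mu_N\,d\mu_N\lesssim N^{-1/2}.
$$
\end{lemma}

\begin{proof}
Put $\eta:=N^{-1/2}$ and $\Pi_j(x):=\prod_{l=1}^j(1+i\eta\cos4^lx)$ for
$0\le j\le N$. Then $1\le|\Pi_j|\le(1+\eta^2)^{N/2}<2$. The difference
$$
\Pi_j-\Pi_{j-1}=i\eta\cos(4^jx)\,\Pi_{j-1}
$$
is bounded by $2\eta$, has mean square at least $\eta^2/2$, and has its frequencies
in the set $\{\frac23\,4^j\le|n|\le\frac43\,4^j\}$. These sets are disjoint, so
$\Pi_N-1$ has mean square at least $1/2$.

Let $A'$ be $\delta$ times the real or the imaginary part of $\Pi_N-1$, whichever
has the larger mean square, and let $A$ be its periodic primitive with mean zero.
Then $|A'|\le3\delta$ and $\sum n^2|\widehat A(n)|^2\ge\delta^2/4$. Moreover,
$A=\sum_{j=1}^NA_j$, where the inequalities of Bernstein and Bohr give
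\begin{equation}\label{Aj}
\|A_j\|_\infty\lesssim\eta\,4^{-j},\qquad \|A_j'\|_\infty\lesssim\eta,\qquad
\|A_j''\|_\infty\lesssim\eta\,4^j .
\end{equation}

For $x<y<z$ put $\ell:=z-x$, $r:=\min(y-x,z-y)$ and
$$
\Delta:=\Big|\frac{A(z)-A(y)}{z-y}-\frac{A(y)-A(x)}{y-x}\Big| .
$$
Since the slope is small, the corresponding triangle on the graph satisfies
$\alpha+\beta\approx\Delta$ and $c\approx\Delta/\ell=|A[x,y,z]|$, where $A[x,y,z]$
is the second divided difference.

Let $e(t):=e^{it}$. By Parseval's identity, as in \cite{MV},
\begin{align*}
c^2(\mu_N)&\gtrsim\iint_{|s|,|t|\le1}\int_0^{2\pi}|A[x,x+s,x+t]|^2\,dx\,ds\,dt\\
&=2\pi\sum_{n\ne0}n^2|\widehat A(n)|^2\iint_{|s|,|t|\le|n|}|e[0,s,t]|^2\,ds\,dt
\gtrsim1 .
\end{align*}
Also, $c$ is bounded on $\Gamma_N^3$ because $A$ is smooth.

By (\ref{Aj}), the contribution of $A_j$ to $\Delta$ is
$O(\eta\min(4^j\ell,1,4^{-j}/r))$. Summing over $j\le N$, we get
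$\Delta\lesssim\eta\min(1,4^N\ell)\log(2\ell/r)$. Therefore the last integral in
the statement is at most a constant times
$$
\int_0^9\int_0^{\ell/2}\frac{\eta^3\min(1,4^N\ell)^3\log^3(2\ell/r)}{\ell^2}
\,dr\,d\ell\lesssim\eta^3\int_0^9\min(1,4^N\ell)^3\,\frac{d\ell}\ell
\lesssim\eta^3N=N^{-1/2}.
$$
\end{proof}

We are now in a position to prove that (d) implies (a).

Expand $\|T_{m,\eps}1\|_{L^2(\mu_N)}^2$ as an integral over the triples with
$|x-y|\ge\eps$ and $|x-z|\ge\eps$. On the part where $|y-z|<\eps$ we have
$|x-z|\ge|x-y|/2$. This part is therefore bounded in modulus by
$$
2\int\mu_N(B(y,\eps))\int_{|x-y|\ge\eps}\frac{d\mu_N(x)}{|x-y|^2}\,d\mu_N(y)
\lesssim1,
$$
uniformly in $m$, $N$ and $\eps$. The remaining part is one sixth of the integral
of $p_m$ over the triples whose sides are all at least $\eps$. By
Lemmas~\ref{lemmode} and~\ref{lemcurve} and dominated convergence,
\begin{equation}\label{lower}
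\liminf_{\eps\to0}\|T_{m,\eps}1\|_{L^2(\mu_N)}^2\ge b\,m^2-C-C(m)N^{-1/2},
\end{equation}
where $b>0$ and $C$ do not depend on $m$ and $N$.

Next, we claim that the norms of $T_\Omega$ on the arcs $e^{i\varphi}\Gamma_N$,
$\varphi\in\T$, $N\ge1$, have a common bound $M_0$. Otherwise they tend to infinity
along a sequence $e^{i\varphi_n}\Gamma_{N_n}$, and we may assume that
$|\varphi_n-\varphi|\le\delta$ for a fixed $\varphi$. Each of these arcs is a graph
of slope at most $5\delta$ over a segment of the line $e^{i\varphi}\R$. Translate
them so that each begins where the previous one ends, and attach a half-line
parallel to $e^{i\varphi}\R$ to the first. The result is a Lipschitz graph of slope
at most $\delta_0$ on which $T_\Omega$ is unbounded. This contradicts (d).

Let $\Omega_\varphi:=\Omega(\cdot+\varphi)$. The operator $T_{\Omega_\varphi}$ on
$\Gamma_N$ is unitarily equivalent to $T_\Omega$ on $e^{i\varphi}\Gamma_N$. For
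fixed $z$, the function $\varphi\mapsto T_{\Omega_\varphi,\eps}1(z)$ has Fourier
coefficients $\widehat\Omega(m)\,T_{m,\eps}1(z)$, and these vanish for even $m$. By
Parseval's identity,
$$
\sum_{m\text{ odd}}|\widehat\Omega(m)|^2\,\|T_{m,\eps}1\|_{L^2(\mu_N)}^2
=\frac1{2\pi}\int_\T\|T_{\Omega_\varphi,\eps}1\|_{L^2(\mu_N)}^2\,d\varphi
\lesssim M_0^2 .
$$
Keep only the terms with $|m|\le m_0$, and let first $\eps\to0$ and then
$N\to\infty$. By (\ref{lower}),
$$
\sum_{|m|\le m_0}m^2|\widehat\Omega(m)|^2\lesssim M_0^2+\|\Omega\|_2^2 .
$$
Since $m_0$ is arbitrary, $\Omega\in W^{1,2}$. The proof of Theorem~\ref{th1} is
complete.

\section{Additional remarks}\label{sec5}

Our results use both the homogeneity of the kernel and the plane. We do not
determine the sharp condition for homogeneous kernels in higher dimensions, and we
do not treat non-homogeneous kernels with respect to general measures.

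On Lipschitz graphs, however, one bounded derivative is enough in complete
generality. By Theorem~\ref{th1}, it cannot be replaced by any H\"older condition
of order less than $1$. The proof needs only a symmetrization in two points. It is
short enough that it may be known, although we have no reference for it.

\begin{proposition}
Let $0<n<d$ and let $K\in C^1(\R^d\setminus\{0\})$ be odd, with
$|K(x)|\le|x|^{-n}$ and $|\nabla K(x)|\le|x|^{-n-1}$. If $A:\R^n\to\R^{d-n}$ is
Lipschitz, then the truncated operators $T_\eps$ with kernel $K(x-y,A(x)-A(y))$ are
uniformly bounded in $L^2(\R^n)$.
\end{proposition}

\begin{proof}
Here constants may depend on $d$ and on the Lipschitz constant of $A$. The kernel
is an antisymmetric Calder\'on-Zygmund kernel on $\R^n$. Fix a cube $Q$ of diameter
$R>\eps$ and put
$$
V(x):=\int_{\eps\le|t|\le R}K(t,A(x)-A(x-t))\,dt .
$$
On $Q$ we have
$|T_\eps\chi_Q-V|\lesssim\log(2R/\operatorname{dist}(x,\partial Q))$. By
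Theorem~\ref{thT1}, it suffices to show that $\|V\|_{L^2(Q)}^2\lesssim|Q|$.
Subtracting a constant from $A$ and multiplying by a cut-off function, we may
assume that $A$ has compact support and $\|\nabla A\|_2^2\lesssim|Q|$. This does
not change $V$ on $Q$.

Write $\nabla_tg(x):=g(x)-g(x-t)$ and $G_t(x):=K(t,\nabla_tA(x))-K(t,0)$. As $K$ is
odd, $V=\int_{\eps\le|t|\le R}G_t\,dt$ and $G_{-t}(x)=-G_t(x+t)$. Moreover,
$$
|G_t(x)-G_t(x')|\le|t|^{-n-1}|\nabla_tA(x)-\nabla_tA(x')| .
$$
By the double integral formula for the $\dot H^{1/2}$-norm,
$\|G_t\|_{\dot H^{1/2}}\le|t|^{-n-1}\|\nabla_tA\|_{\dot H^{1/2}}$. Hence, for a test
function $g$,
\begin{align*}
\Big|\int Vg\Big|&=\frac12\Big|\int_{\eps\le|t|\le R}\int G_t\,\nabla_tg\,dx\,dt\Big|\\
&\le\Big(\int\frac{\|\nabla_tA\|_{\dot H^{1/2}}^2}{|t|^{n+1}}\,dt\Big)^{1/2}
\Big(\int\frac{\|\nabla_tg\|_{\dot H^{-1/2}}^2}{|t|^{n+1}}\,dt\Big)^{1/2}
\lesssim\|\nabla A\|_2\,\|g\|_2 .
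\end{align*}
The last step uses Plancherel's theorem and
$\int|1-e^{it\cdot\xi}|^2|t|^{-n-1}dt=C(n)|\xi|$.
\end{proof}

\end{document}
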